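\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathcal B}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}

\begin{document}
\title[Hyperbolic closed orbits of expansive flows]{Hyperbolic closed orbits for expansive geodesic and Hamiltonian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Expansivity is a topological substitute for hyperbolicity, and it is compatible with zero Lyapunov exponents. We prove that an expansive $C^\infty$ geodesic, Reeb or Hamiltonian flow on a closed manifold of any dimension nevertheless has a hyperbolic closed orbit with a transverse homoclinic orbit. Without expansivity, such a flow has either a uniformly hyperbolic horseshoe or arbitrarily thin strips of parallel orbits. For an expansive geodesic flow without conjugate points, we also show that the unit tangent bundle is a single homoclinic class. Thus hyperbolic closed geodesics are dense and the manifold has rank 1. Entropy accounts for only one positive exponent, so we construct the expanding directions one at a time. The main step shows that every smooth disc which stays small in the past has a piece that is expanded onto a disc of uniformly bounded geometry.
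\end{abstract}
\maketitle

\section{Introduction}
Let $(f_t)$ be the flow of a nowhere vanishing $C^\infty$ vector field $X$ on a closed manifold $V$ of dimension $d+1\ge2$. The main example is the geodesic flow on the unit tangent bundle $T^1M$ of a closed Riemannian manifold. Bowen's approach to equilibrium states \cite{Bo,Fr} asks only for two topological properties of the flow, expansivity and specification. Non-uniform versions of these were verified for rank 1 manifolds of non-positive curvature in \cite{BCFT}, and Call and Thompson \cite{CT} used them to obtain the Kolmogorov property. Their passage to the Bernoulli property uses Pesin theory, with non-zero Lyapunov exponents supplied by the curvature and rank hypotheses. This leads to the question of whether topological hypotheses force any true hyperbolicity by themselves. We show that for geodesic flows, expansivity does.

We need a few definitions. For $x\in V$, let $\Sigma_x$ be the image under $\exp_x$ of a ball of small fixed radius in $X(x)^\perp$. Let $P^t_x$ be the locally defined holonomy map from $\Sigma_x$ to $\Sigma_{f_tx}$ along the orbit of $x$. Put
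\[
\Gamma_\eps(x)=\{y\in\Sigma_x : P_x^ty\text{ is defined and within }\eps\text{ of }f_tx\text{ for all }t\in\R\}.
\]
An \emph{$\eps$-strip} is a connected subset of some $\Gamma_\eps(x)$ with more than one point. Flat strips in non-positive curvature are the model. The flow has \emph{no thin strips} if for some $\eps>0$ there is no $\eps$-strip. This is continuum-wise expansivity \cite{Kato,ACP}, expressed using sections. A flow which is expansive in the sense of \cite{BW} has no thin strips, because $\Gamma_\eps(x)=\{x\}$ for small $\eps$.

We call the flow \emph{transversally symplectic} if it preserves a smooth 2-form whose kernel is $\R X$. This includes Riemannian and Finsler geodesic flows, Reeb flows, Hamiltonian flows on compact regular energy levels, and suspensions of symplectic diffeomorphisms.

\begin{thmx}\label{A}
Let $(f_t)$ be a transversally symplectic $C^\infty$ flow on a closed manifold. If it has no thin strips, and in particular if it is expansive, then it has a hyperbolic closed orbit with a transverse homoclinic orbit.
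\end{thmx}

The flow therefore contains a uniformly hyperbolic horseshoe. It has exponentially many hyperbolic closed orbits, and hyperbolic measures of positive entropy. The hypothesis cannot be weakened to positive entropy: the product of a hyperbolic surface with a circle has no hyperbolic closed geodesic. The conclusion cannot be strengthened to the Anosov property: consider a surface whose curvature vanishes along one closed geodesic and is negative elsewhere.

When $\dim V=3$, Theorem \ref{A} is known. The entropy is positive \cite{ACP}, so Ruelle's inequality gives a hyperbolic measure, and the flow version of Katok's horseshoe theorem \cite{Ka} applies. In higher dimensions, this argument yields just one positive and one negative exponent, and Katok's theorem is not available. Hyperbolicity is also known when expansivity persists under $C^1$ perturbations of the flow \cite{Ma1,Ru1}, but those arguments say nothing about a single flow. Recent work on manifolds without conjugate points takes the existence of a hyperbolic closed geodesic as a hypothesis \cite{MR,GGR}. To our knowledge, Theorem \ref{A} is new when $\dim V>3$, even for such manifolds. In that setting we prove more.

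\begin{thmx}\label{B}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension at least $2$, without conjugate points, whose geodesic flow is expansive. Then $T^1M$ is the homoclinic class of a hyperbolic closed geodesic. In particular, hyperbolic closed geodesics are dense in $T^1M$.
\end{thmx}

Along a hyperbolic closed geodesic, the Green bundles are the stable and unstable bundles. Hence they are transverse on a dense set, and $M$ has rank 1 in this sense. We assume nothing about the sign of the curvature or the continuity of these bundles.

We describe the strategy. Our central result is Theorem \ref{expansion}, which needs no symplectic structure. It says that a smooth $k$-dimensional disc which stays small for a long time in the past has a piece that is expanded onto a disc of uniformly bounded geometry. The proof is by induction on $k$. We view a $(k+1)$-disc as a one-parameter family of $k$-discs, called a slab. The inductive hypothesis lets us move all of its leaves forward together. Since there are no thin strips, the slab must widen, and we can then keep half of the parameter interval and repeat. For $k=0$ this is the classical splitting of unstable continua \cite{Ma2,Kato}.

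There are two difficulties. First, the leaves might separate only at places which the inductive hypothesis does not allow us to follow. We exclude this with a quantitative unique continuation argument (Lemma \ref{cube}). Second, the slab may become badly folded. We recover bounded geometry by rescaling at a point of maximal derivative, as in Brody's lemma \cite{Br}. We also use Yomdin's observation \cite{Yo} that a slow exponential rescaling controls derivatives of high order. Times of bounded geometry play a related role for curves on surfaces in \cite{Bu}.

To prove Theorem \ref{A}, we take $k$ to be the largest number of positive exponents of an ergodic measure. Then slabs cannot keep widening, so the graph transform contracts. This replaces the closing lemma. The resulting closed orbits attract their center manifolds, and the symplectic form forces these manifolds to be trivial.

In \S\ref{background}, we collect background. In \S\ref{graphs}, we state Theorem \ref{expansion} and set up the graph transform. We study slabs in \S\ref{growth} and complete the induction in \S\ref{induction}. We prove Theorem \ref{A} in \S\ref{closed}. In \S\ref{density}, we prove Theorem \ref{B} and say what our method leaves open.

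\section{Background}\label{background}

\subsection{Setting}
From now on, $(f_t)$ has no thin strips. The symplectic form is not used before \S\ref{symplectic}. The sections $\Sigma_x$ are uniformly transverse to $X$, and an orbit segment shorter than a fixed constant meets each of them at most once. A point near $x$ reaches $\Sigma_x$ after a unique short time, positive or negative. We call this operation \emph{sliding}.

For a map $g$ on a cube, let $\|g\|_R=\max_{0\le j\le R}\sup|d^jg|$, using operator norms. For maps into $V$, we use a fixed embedding of $V$ in Euclidean space. We will often use the interpolation inequality
\begin{equation}\label{interp}
\|g\|_j\le C\|g\|_i^{(R-j)/(R-i)}\|g\|_R^{(j-i)/(R-i)}\qquad(i<j<R).
\end{equation}

\subsection{Tubes}
Let $Z$ be compact and $\sigma:Z\to V$ continuous. A \emph{tube} of $\sigma$ is a continuous function $\theta:Z\times[0,1]\to\R$ with $\theta(\cdot,0)=0$. Its \emph{diameter} is
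\[
\max_{0\le\lambda\le1}\operatorname{diam}\{f_{\theta(z,\lambda)}\sigma(z):z\in Z\}.
\]
Its \emph{flight time} is $\tau=\theta(\cdot,1)$, and its \emph{end} is the map $z\mapsto f_{\tau(z)}\sigma(z)$. Tubes can be reversed, concatenated, and pulled back by maps into $Z$. These operations preserve an upper bound on the diameter.

Fix a small $\eps$ for which there is no $\eps$-strip. Fix a small $c>0$ so that any point within $c$ of $x$ slides to a point of $\Sigma_x$ within $\eps$ of $x$. We say that $\sigma$ has a \emph{future of length $T$} if it has a tube of diameter at most $c$ with $\tau\ge T$. A \emph{past of length $T$} is defined in the same way, with $\tau\le-T$.

\begin{lem}\label{tubes}
For every $\delta>0$ there is $T$ with the following property. If $Z$ is connected, $\sigma(Z)$ lies in one of the sections, and $\sigma$ has a past and a future of length $T$, then $\operatorname{diam}\sigma(Z)<\delta$.
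\end{lem}
\begin{proof}
Choose $z_0\in Z$, put $x=\sigma(z_0)$, and slide $\sigma$ to a map $\bar\sigma:Z\to\Sigma_x$. The diameters of $\sigma(Z)$ and $\bar\sigma(Z)$ are comparable. Along either tube, slide $f_{\theta(z,\lambda)}\sigma(z)$ to $\Sigma_{f_tx}$, where $t=\theta(z_0,\lambda)$. By continuity in $\lambda$ and uniqueness of sliding, the result is $P^t_x\bar\sigma(z)$. So $P_x^t\bar\sigma(Z)$ stays within $\eps$ of $f_tx$ for $|t|\le T$. If the lemma failed, a Hausdorff limit of these continua as $T\to\infty$ would be an $\eps$-strip.
\end{proof}

\subsection{Exponents and homoclinic classes}\label{pesin}
Let $\PP^t$ be the linear flow induced by $df_t$ on $\mathcal N=TV/\R X$. Lyapunov exponents refer to this flow and are counted with multiplicity. We use the unstable manifold theorem \cite{Rue} in the following form. If an ergodic measure has exactly $k$ positive exponents, then through almost every point there is a $C^\infty$ disc of dimension $k$, nowhere tangent to $X$, whose images under $f_{-t}$ have diameter tending to $0$. A small enough piece of this disc has pasts of every length.

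The \emph{homoclinic class} of a hyperbolic closed orbit $\gamma$ is the closure of the union of the hyperbolic closed orbits $\gamma'$ such that $W^u(\gamma)$ meets $W^s(\gamma')$ transversally and $W^u(\gamma')$ meets $W^s(\gamma)$ transversally. By the inclination lemma and the Birkhoff--Smale theorem \cite{KH}, it contains every cycle of transverse heteroclinic orbits through $\gamma$.

\subsection{Weighted composition operators}
The next estimate is of Lasota--Yorke type.

\begin{lem}\label{LY}
Let $\psi$ map a cube into itself, with $|d\psi|\le\vartheta$. Let $S$ be a matrix function with $\|S\|_0\le L$, and suppose that $\|\psi\|_R,\|S\|_R\le B$. Then
\[
\|S\cdot(\Delta\circ\psi)\|_R\le2L\vartheta^R\|\Delta\|_R+C\|\Delta\|_0
\]
for every $C^R$ vector function $\Delta$, where $C$ depends only on $R,B,L,\vartheta$ and the cube.
\end{lem}
\begin{proof}
By the chain rule, the left side is at most $L\vartheta^R\|\Delta\|_R+C\|\Delta\|_{R-1}$. Apply \eqref{interp} and Young's inequality to the last term.
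\end{proof}

\section{Discs and graph transforms}\label{graphs}

\subsection{The expansion theorem}
Let $Q=[-1,1]^k$, which is a point if $k=0$. An \emph{$(A,r)$-disc} of dimension $k$ is a $C^r$ map $\sigma:Q\to V$ with $\|\sigma\|_r\le A$ such that the class of $d\sigma(v)$ in $\mathcal N$ always has norm at least $|v|/A$.

\begin{thm}\label{expansion}
Let $0\le k\le d$ and $0<b\le c$. There are $r\ge2$ and $A_*$ such that for every $A\ge1$ there is $T$ with the following property. Let $\sigma$ be an $(A,r)$-disc of dimension $k$ with a past of length $T$. Then there are a $C^1$ map $\psi:Q\to Q$ with $|d\psi|\le1/A$ and a tube $\theta$ of $\sigma\circ\psi$ such that:
\begin{enumerate}
\item the tube has diameter at most $b$, and $|\theta|\le T$;
\item its flight time is $C^1$, with $\tau\ge2$ and $|d\tau|\le A_*$;
\item its end is an $(A_*,r)$-disc.
\end{enumerate}
\end{thm}

The essential point is that $A_*$ does not depend on $A$. The case $k=0$ is trivial. In the rest of this section and in \S\ref{growth}, we assume that the theorem holds in dimension $k$. We fix $b\le c$, and take the constants $r,A_*$ that it provides for $b/2$.

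\subsection{Steps}\label{steps}
Write points of $\R^d$ as $(u,y)\in\R^k\times\R^{d-k}$. A \emph{chart} is a map $\kappa(z)=\exp_x(\rho Oz)$, where $O:\R^d\to X(x)^\perp$ is an isometry. We fix a small $\rho>0$ and finitely many charts with the following property. Every $(A_*,r)$-disc has a piece, reparametrized by a map $Q\to Q$ with derivative $O(\rho)$, which slides in time $O(\rho)$ to a map
\[
u\mapsto\kappa(u,h(u)),\qquad \|h\|_r\le1/2.
\]
To see that this is possible, center a chart on the disc so that $\R^k$ corresponds to its tangent space modulo $X$. Rescaling by $\rho$ gives $\|h\|_r=O(\rho)$. Then replace $(x,O)$ by a nearby element of a sufficiently dense finite set.

A \emph{graph} is one of these charts together with a map $h:Q\to\R^{d-k}$ satisfying $\|h\|_r\le1$. We identify it with the map $u\mapsto\kappa(u,h(u))$.

Let $Q'\subset Q$ be a cube of side $\eta$. The part of a graph over the concentric half of $Q'$ is an $(A,r)$-disc, with $A$ depending only on $\eta$. Suppose that the graph $(\kappa,h)$ has a past of length $T=T(\eta)$. Apply Theorem \ref{expansion} to this disc, and slide a piece of the end to a graph $(\kappa',h')$ with $\|h'\|_r\le1/2$. The backward holonomy from $\kappa'$ to $\kappa$ along the resulting orbit segments extends to a smooth map
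\[
G=(G_1,G_2):\{(u,y):u\in Q,\ |y-h'(u)|\le a\}\to Q'\times\R^{d-k}.
\]
We call $G$ a \emph{step into $Q'$} with \emph{reference graph} $h$. If $\rho$ was chosen small enough, independently of $\eta$, and $a=a(\eta)$ is small, then it has the following properties.
\begin{itemize}
\item We have $G(u,h'(u))=(\psi(u),h(\psi(u)))$, where $|d\psi|\le1/4$ and $\psi(Q)$ lies in the concentric half of $Q'$.
\item The flight time lies in $[1,T+1]$. Hence $(dG)^{-1}$ and all derivatives of $G$ and of the flight time have bounds depending only on $\eta$ and the order.
\item A tube of diameter at most $b$ joins $\kappa\circ G$ to $\kappa'$. It is obtained by extending the tube over the graph of $h'$, using $|\theta|\le T$ and uniform continuity.
\item The map $G$ is injective. Indeed, by (2) the flight time oscillates by $O(\rho)$, so two points with the same image lie on one short orbit segment and in one section.
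\end{itemize}

A step also transforms functions $g$ close to $h$. We define $g'$ and $\psi_g$ by
\begin{equation}\label{transform}
G(u,g'(u))=\big(\psi_g(u),g(\psi_g(u))\big).
\end{equation}
A prime on a function always denotes its transform.

\begin{lem}\label{GT}
There are $w,L,R_0$ and constants $C_R$, depending only on $\eta$, such that \eqref{transform} has a unique solution whenever $\|g\|_2\le1$ and $\|g-h\|_0\le w$. For such functions, the following hold.
\begin{enumerate}
\item[(a)] We have $|v|/L\le|d\psi_g(v)|\le|v|/2$.
\item[(b)] For each $R$, the norms $\|g'\|_R$ and $\|\psi_g\|_R$ are bounded in terms of $\|g\|_R$. For $R\ge R_0$, we have $\|g'\|_R\le\frac12\|g\|_R+C_R$.
\item[(c)] We have $g_1'-g_2'=S\cdot\big((g_1-g_2)\circ\psi_{g_1}\big)$, where $\|S^{\pm1}\|_0\le L$, and $\|S^{\pm1}\|_R$ is bounded in terms of $\|g_1\|_{R+1}$ and $\|g_2\|_{R+1}$.
\end{enumerate}
\end{lem}
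\begin{proof}
Put $H_g=G_2-g\circ G_1$. The matrix $dH_h=(-dh,I)\,dG$ has a bounded right inverse, and $\partial_uH_h=-\partial_yH_h\,dh'$ along the graph of $h'$. So $\partial_yH_h$ has a bounded inverse there. By \eqref{interp}, $g$ is $C^1$-close to $h$, and $dg$ is uniformly Lipschitz. After decreasing $a$ and then $w$, the matrix $\partial_yH_g(u,y)$ is therefore uniformly close to $\partial_yH_h(u,h'(u))$ on the domain of $G$. The implicit function theorem gives a unique zero $y=g'(u)$, and $g'$ is $C^1$-close to $h'$. This proves (a) and the first part of (b).

We have $H_{g_2}(u,g_1'(u))=(g_1-g_2)(\psi_{g_1}(u))$ and $H_{g_2}(u,g_2'(u))=0$. So (c) holds, with $S^{-1}$ the average of $\partial_yH_{g_2}$ over the segment between these two points.

For the rest of (b), differentiate \eqref{transform}. This expresses $dg'(u)$ and $d\psi_g(u)$ as smooth functions of $u$, $g'(u)$ and $dg(\psi_g(u))$. Differentiate $R-1$ more times. The only term containing $d^Rg$ is bounded by $C2^{1-R}\|g\|_R$, with $C$ independent of $R$. Every other term, and every term in a lower derivative of $g'$, is bounded by a constant times a possibly empty product $\prod_i\|g\|_{j_i}$, where
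\[
2\le j_i\le R-1,\qquad \textstyle\sum_i(j_i-1)\le R-1.
\]
These conditions imply $\sum_i(j_i-2)\le R-3$. Since $\|g\|_2\le1$, \eqref{interp} bounds the product by a constant times $(1+\|g\|_R)^{(R-3)/(R-2)}$. Choose $R_0\ge3$ with $C2^{1-R_0}\le1/4$, and absorb the sublinear terms.
\end{proof}

\subsection{Slabs}
A \emph{slab} is a family of graphs $(g_s)_{s\in J}$ in one chart, where $J$ is a compact interval and $g_s(u)$ is $C^1$ in $(u,s)$. The graphs $g_s$ are its \emph{leaves}, and its \emph{width} is $\max_{s,\tilde s}\|g_s-g_{\tilde s}\|_0$. A step \emph{applies} to the slab if every leaf is within $w$ of the reference graph and every $g_s'$ is again a graph. The new slab inherits the past of the old one, lengthened by at least $1$. Its width is at most $L$ times the old width. By Lemma \ref{GT}(c),
\begin{equation}\label{ds}
\partial_sg'_s=S_s\cdot\big((\partial_sg_s)\circ\psi_{g_s}\big),\qquad S_s(u)=\big(\partial_yH_{g_s}(u,g_s'(u))\big)^{-1}.
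\end{equation}

\begin{lem}\label{separate}
For every $\delta'>0$ there is $N$ with the following property. Suppose that a slab has a past of length $N$, and that its two end leaves differ by at least $\delta'$ at every point of a cube $Q'$. Then one cannot apply $N$ successive steps to it, the first of them into $Q'$.
\end{lem}
\begin{proof}
Suppose that one can. Pull back the curve $\{u=0\}$ of the last slab. This gives a curve in the first slab with a past and a future of length $N$. Its endpoints lie on the end leaves, over $Q'$. The leaves are 1-Lipschitz, so the endpoints are at least $\delta'/2$ apart in the chart. For large $N$, this contradicts Lemma \ref{tubes}.
\end{proof}

\section{Growth of slabs}\label{growth}
We call steps into cubes of side $1/2$ \emph{standard}. From now on, $L\ge2$, $R_0>r$ and $C_R\ge1$ denote their constants in Lemma \ref{GT}. A graph is \emph{$R$-tame} if $\|g\|_j\le4C_j$ for $R_0\le j\le R$. Standard steps preserve this property. They make any $C^R$ graph $R$-tame after a number of steps bounded in terms of its $C^R$ norm.

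\subsection{Separating two leaves on a cube of fixed size}
To use Lemma \ref{separate}, we need a cube on which the end leaves are apart. Its size must not depend on the width of the slab, because a step into a smaller cube applies only to thinner slabs.

\begin{lem}\label{cube}
There are $R_1\ge R_0$ and $\eta>0$ such that for every large $m$ there is $\delta'>0$ with the following property. Let $g_i,\tilde g_i$, for $-m\le i\le m$, be graphs obtained from two $R_1$-tame graphs $g_{-m},\tilde g_{-m}$ by the same sequence of standard steps. Put $\Delta_i=g_i-\tilde g_i$. If $\|\Delta_0\|_0\ge L^{-3m}$, then for some $0\le i<m$ we have $|\Delta_i|\ge\delta'$ on a cube of side $\eta$.
\end{lem}
\begin{proof}
This is trivial if $k=0$. Otherwise, write $\Delta_{i+1}=S_i\cdot(\Delta_i\circ\psi_i)$ as in Lemma \ref{GT}(c). Set $u_m=0$ and $u_i=\psi_i(u_{i+1})$. Fix $R\ge R_0$ with $2^R\ge2L^4$, and put
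\[
a_i=\max_{j\le R}|d^j\Delta_i(u_i)|.
\]
We will choose $R_1>R+1$. Both $S_i$ and $d\psi_i$ have bounded inverses, so the $R$-jet of $\Delta_{i+1}$ at $u_{i+1}$ controls that of $\Delta_i$ at $u_i$. Thus $a_{i+1}\ge a_i/\Lambda$. The constant $\Lambda\ge1$ uses only the bounds on derivatives of order at most $R+1$, so it does not depend on $R_1$.

The set $\psi_{-m}\circ\dots\circ\psi_{-1}(Q)$ contains $u_{-m}$ and has diameter $O(2^{-m})$. Taylor's formula gives
\[
L^{-3m}\le\|\Delta_0\|_0\le CL^m(a_{-m}+2^{-mR}).
\]
For large $m$, it follows that $a_{-m}\ge L^{-5m}$. With $\beta=L^{-5}\Lambda^{-2}$, we obtain
\begin{equation}\label{lower}
\|\Delta_i\|_R\ge a_i\ge\beta^m\qquad(0\le i\le m).
\end{equation}
Now choose $R'>R$ so that $\gamma=2L2^{-R'}<\beta/2$, and set $R_1=R'+1$. By Lemma \ref{LY},
\[
\|\Delta_{i+1}\|_{R'}\le\gamma\|\Delta_i\|_{R'}+C'\|\Delta_i\|_0,
\]
with $C'$ independent of $m$. Suppose that $C'\|\Delta_i\|_0\le\gamma\|\Delta_i\|_{R'}$ for all $0\le i<m$. Then $\|\Delta_m\|_{R'}\le8C_{R'}(2\gamma)^m$, which contradicts \eqref{lower} for large $m$. So for some such $i$,
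\[
\|\Delta_i\|_0\ge\frac{\gamma}{C'}\|\Delta_i\|_{R'}\ge\frac\gamma{C'}\max\{\|\Delta_i\|_1,\beta^m\}.
\]
Hence $|\Delta_i|$ is at least half of its maximum on a cube whose side $\eta$ depends only on $k$ and $\gamma/C'$. Take $\delta'=\gamma\beta^m/(2C')$.
\end{proof}

We now say \emph{tame} for $R_1$-tame. We call steps into cubes of this side $\eta$ \emph{special}, and write $K\ge L$ for their constant $L$ in Lemma \ref{GT}. There is $m_0$ such that a special step followed by $m_0$ standard steps takes tame graphs to tame graphs. The $C^{r+1}$ norms are uniformly bounded along the way.

Decrease $w$ so that it serves for both kinds of step. By \eqref{interp}, we may also assume that $\|g'-h'\|_r\le1/4$ whenever $g$ and the reference graph $h$ obey these $C^{r+1}$ bounds and $\|g-h\|_0\le w$. Then
\begin{equation}\label{margin}
\|g'\|_r\le3/4,
\end{equation}
so $g'$ is again a graph. Unless we say otherwise, the reference graph for a step applied to a slab is its left end leaf. Such a step is thus available whenever these bounds hold, the width is at most $w$, and the past is long enough.

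\subsection{Halving the parameter interval}
Given $m$ and $T$, put $\delta=L^{-3m}$. We call a slab \emph{ripe} if:
\begin{enumerate}
\item it is obtained from a slab with tame leaves by $m$ standard steps;
\item its width is $\delta$, and is attained by its two end leaves;
\item it has a past of length $T$.
\end{enumerate}
A slab of width at least $\delta$ which satisfies (1) and (3) contains a ripe slab: restrict to a shortest interval on which the width is at least $\delta$.

\begin{prop}\label{halve}
For every large $m$ there are $T$ and $N$ with the following property. Any ripe slab over $J$ is taken, by at most $N$ standard or special steps, to a slab containing a ripe slab over an interval of length at most $|J|/2$.
\end{prop}
\begin{proof}
Take $m$ so large that Lemma \ref{cube} holds and
\[
\max\{KL^{m_0-m},2L\delta\}\le w.
\]
We can apply $m$ standard steps, since the width remains at most $L^{-2m}$. By Lemma \ref{cube}, after some $i<m$ of them the end leaves differ by at least $\delta'$ on a cube $Q'$ of side $\eta$. Keep only these first $i$ steps.

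Next apply a special step into $Q'$, followed by $m_0+m$ standard steps. The width remains at most $KL^{m_0-m}$, so all these steps apply. After that, continue with standard steps for as long as the width is less than $2\delta$. If $T$ is large enough, Lemma \ref{separate} shows that we stop within a number of steps depending only on $m$.

The final slab satisfies (1) and (3), and has two leaves at distance at least $2\delta$. By continuity and the triangle inequality, some leaf between them is at distance at least $\delta$ from each. This leaf divides $J$ into two intervals on which the width is at least $\delta$. The shorter one carries the required ripe slab.
\end{proof}

Iterating the proposition from a ripe slab gives an infinite sequence of slabs $(g_{n,s})_{s\in J_n}$. Each is obtained from the previous one by one step, possibly followed by a restriction. We have $|J_n|\le2^{1-n/N}|J_0|$. Every width is at least $w_1=\delta K^{-N}$, because width $\delta$ is reached within the next $N$ steps. Put $\chi=(\log2)/(2N)$ and $\Lambda_n=\sup_{u,s}|\partial_sg_{n,s}(u)|$. Then
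\begin{equation}\label{exp}
\Lambda_n\ge\frac{w_1}{|J_n|}\ge\frac{w_1}{2|J_0|}\,e^{2\chi n}.
\end{equation}

\section{Proof of the expansion theorem}\label{induction}
Assume Theorem \ref{expansion} in dimension $k<d$. We prove it in dimension $k+1$, for the number $b$ fixed in \S\ref{graphs}. Fix $m$ as in Proposition \ref{halve}, and put $\vartheta=e^{-\chi/2}$. Choose $r'\ge R_1$ so large that the inequality in Lemma \ref{GT}(b) holds at order $r'$ for both kinds of step, and
\begin{equation}\label{rprime}
2K\vartheta^{r'-1}\le1/2.
\end{equation}
Let $B$ be four times the larger of the two constants $C_{r'}$. Both kinds of step preserve the bound $\|g\|_{r'}\le B$.

Let $\sigma(u,s)$ be an $(A,r')$-disc of dimension $k+1$, with a past whose length is large in terms of $A$. We write $C(A)$ for constants that may depend on $A$. The constants chosen above do not.

\subsection{Producing a ripe slab}
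Apply the inductive hypothesis to the middle half of $\sigma(\cdot,0)$, and slide a piece of the end to a graph of norm at most $1/2$. The map $(u,s,t)\mapsto f_t\sigma(u,s)$ is an immersion, with bounds depending on $A$ for the relevant times. So the implicit function theorem gives a slab $(g_s)_{0\le s\le s_0}$ with
\[
\kappa(u,g_s(u))=f_{\tau(u,s)}\sigma(\psi(u,s),s).
\]
Here $g,\psi,\tau$ have $C^{r'}$ norm at most $C(A)$ in $(u,s)$, and $|\partial_sg|\ge1/C(A)$. For small $s_0=s_0(A)$, the corresponding tube has diameter at most $b$, and the end leaves differ everywhere by at least $s_0/C(A)$.

A number of standard steps bounded in terms of $A$ makes the leaves tame, with $\|g_s\|_{r'}\le B$. Choose $s_0$ so small that these steps, and $m$ more, apply and leave the width below $2\delta$. Continue with standard steps until the width reaches $2\delta$. By Lemma \ref{separate}, this takes at most $C(A)$ steps. The result contains a ripe slab.

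We now have the sequence of slabs in \eqref{exp}, with $|J_0|\le1$. Every leaf satisfies $\|g_{n,s}\|_{r'}\le B$. The first slab has $C^{r'}$ norm at most $C(A)$ in $(u,s)$.

\subsection{Rescaling}
Take a large integer $n_1=n_1(A)$. Choose $n\le n_1$ to maximize $e^{-\chi n}\Lambda_n$, and call the maximum $\Phi$. By \eqref{exp} and \eqref{ds},
\[
\tfrac12w_1e^{\chi n_1}\le\Phi\le C(A)K^n.
\]
So the choice of $n_1$ makes both $\Phi$ and $n$ as large as we like.

Let $0<\epsilon\le w_1$ be a small constant, to be chosen independently of $A$. For $j\le n$, put $\ell_j=\epsilon e^{-\chi j}/\Phi$. Then $\ell_j\le\epsilon/\Lambda_j\le|J_j|$. We can therefore choose nested intervals $I_n\subset\dots\subset I_0$, with $I_j\subset J_j$ and $|I_j|=\ell_j$, such that the supremum $\Lambda_n$ is attained over $I_n$.

Parametrize each $I_j$ affinely by $[0,1]$. The $j$-th slab becomes a function $\hat g_j$ on $Q\times[0,1]$. Put $D_j=\partial_s\hat g_j$. By construction,
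\[
\|D_j\|_0\le\epsilon\quad(j\le n),\qquad \|D_n\|_0=\epsilon.
\]
Equation \eqref{ds} becomes
\[
D_{j+1}=\hat S_j\cdot(D_j\circ\Psi_j),\qquad\|\hat S_j\|_0\le K.
\]
The first component of $\Psi_j$ is $G_1(u,\hat g_{j+1}(u,s))$, and the second is affine in $s$ with slope $e^{-\chi}$. The first component has $u$-derivative at most $1/2$ and $s$-derivative $O(\epsilon)$. Hence $|d\Psi_j|\le e^{-\chi}+O(\epsilon)\le\vartheta$ for small $\epsilon$.

We claim that $\|D_j\|_{r'-1}\le1$ for all $j\le n$. This holds for $j=0$ because $\ell_0C(A)\le1$. Suppose that it holds for $j$. Every partial derivative of $\hat g_j$ is either a derivative in $u$ alone or a derivative of $D_j$. So $\|\hat g_j\|_{r'}$ is bounded in terms of $B$. By \eqref{transform} and \eqref{ds}, the $C^{r'-1}$ norms of $\Psi_j$ and $\hat S_j$ are then bounded independently of $j$, $\epsilon$ and $A$. Lemma \ref{LY} and \eqref{rprime} give
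\[
\|D_{j+1}\|_{r'-1}\le\tfrac12+C\epsilon\le1
\]
if $\epsilon$ is small. This fixes $\epsilon$ and proves the claim.

In particular, $|D_n|\ge\epsilon/2$ on a $(k+1)$-dimensional cube of side comparable to $\epsilon$. Parametrize this cube affinely by $[-1,1]^{k+1}$. On it, the map $(u,s)\mapsto\kappa(u,\hat g_n(u,s))$ is an $(A_*',r')$-disc, with $A_*'$ independent of $A$.

Concatenating the tubes of all the steps shows that this disc is the end of a tube of $\sigma\circ\psi$ of diameter at most $b$. The map $\psi$ contains the factor $\Psi_0\circ\dots\circ\Psi_{n-1}$, so $|d\psi|\le C(A)\vartheta^n\le1/A$. The times in the tube are bounded in terms of $A$, and the flight time is at least $n\ge2$. Finally, the flight time of the $j$-th step has bounded derivative in the coordinates of $\hat g_{j+1}$. Therefore
\[
|d\tau|\le C\sum_{i\ge0}\vartheta^i+C(A)\vartheta^n,
\]
which is bounded independently of $A$ once $n$ is large. This proves Theorem \ref{expansion}. \qed

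\section{Hyperbolic closed orbits}\label{closed}
Let $k$ be the largest number of positive exponents of an ergodic invariant probability measure. We use the constructions of \S\S\ref{graphs}--\ref{growth} in this dimension, with $b=c$. All reference graphs of standard steps in the following definition are tame. Let $e(n)$ be the supremum of the widths of the slabs obtained from slabs with tame leaves by $n$ standard steps.

\subsection{Contraction of the graph transform}

\begin{lem}\label{contract}
We have $e(n)\to0$.
\end{lem}
\begin{proof}
Suppose not. Choose a large $m$ with $L^{-3m}<\limsup e(n)$. A slab obtained by $n$ steps has a past of length $n$, so a ripe slab exists. Consider the sequence in \eqref{exp}.

Take a point at which $\Lambda_n$ is attained, and follow its orbit back through the $n$ steps. This segment has length between $n$ and $Cn$. Along it, the tangent spaces to the leaf and to the slab define a $\PP^t$-invariant flag $E\subset E'\subset\mathcal N$, of dimensions $k$ and $k+1$. By Lemma \ref{GT}(a), there are $C,\lambda>0$ such that
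\begin{equation}\label{uniform}
|\PP^tv|\ge C^{-1}e^{\lambda t}|v|\qquad(v\in E,\ t\ge0)
\end{equation}
on every subsegment. The vector $\partial_sg$ represents a generator of $E'/E$. By \eqref{exp}, this line is expanded by at least $C^{-1}e^{2\chi n}$ over the whole segment.

Take a limit of the empirical measures of these segments on the compact bundle of flags. It is invariant, and \eqref{uniform} holds on its support. The infinitesimal growth rate of $E'/E$ is a continuous function with positive integral, so it has positive integral for some ergodic component. For this component, all $k+1$ exponents of $E'$ are positive. Its projection to $V$ contradicts the definition of $k$.
\end{proof}

Choose $n_0$ with $e(n)\le w$ for $n\ge n_0$, and put $\alpha=wL^{-n_0}$. A \emph{state} is a tame $C^\infty$ graph whose past is long enough to define standard steps. Its transform under any of its own standard steps is again a state. States exist: apply Theorem \ref{expansion} to a disc from \S\ref{pesin}, slide to a graph, and apply standard steps.

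Let $h$ be a state, and let $g$ be a tame graph in the same chart with $\|g-h\|_0\le\alpha$. The segment from $h$ to $g$ is a slab with tame leaves. Every sequence of standard steps of $h$ applies to this slab. Indeed, its width after $n$ steps is at most
\begin{equation}\label{stable}
\min\{L^n\|g-h\|_0,\ e(n)\}\le w.
\end{equation}

If $k=0$, this shows that all sufficiently short transverse arcs have futures of every length. By Lemma \ref{tubes}, the same cannot also be true for the reversed flow. After reversing time if necessary, we may therefore assume that $k\ge1$.

\subsection{A general statement on closed orbits}\label{loops}

\begin{prop}\label{general}
There is a set of closed orbits, each carrying an invariant $k$-dimensional subbundle $E\subset\mathcal N$ that satisfies \eqref{uniform} with constants independent of the orbit, such that the number of these orbits with period at most $t$ grows at least exponentially in $t$.
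\end{prop}
\begin{proof}
Choose $n_2\ge\max\{n_0,1\}$ with $e(n_2)\le\alpha/4$. There are finitely many charts, so we can choose a finite set of states, called \emph{vertices}, which is $\alpha/4$-dense among states in the norm $\|\cdot\|_0$. For a vertex $v$, let $\BB_v$ be the convex set of tame graphs in its chart within $\alpha$ of $v$.

At each vertex $v$, choose two sequences of $n_2$ standard steps whose first steps are into disjoint cubes. By \eqref{stable}, each sequence maps $\BB_v$ into the set of tame graphs within $\alpha/2$ of some vertex $v'$. Regard it as an edge from $v$ to $v'$.

A loop at $v$ consisting of $n$ steps defines a map $\TT:\BB_v\to\BB_v$. By convexity, $\TT^j\BB_v$ has diameter at most $e(jn)$. So $\TT^jv$ converges uniformly. By Lemma \ref{GT}(b) and \eqref{interp}, it converges in every $C^R$ norm, to a fixed point $h^*\in\BB_v$. The composition of the corresponding maps $\psi$ is a contraction of $Q$ into its interior. Let $u^*$ be its fixed point. Then $z^*=(u^*,h^*(u^*))$ lies on a closed orbit of period at most $Cn$. By Lemma \ref{GT}(a), the tangent space to the graph of $h^*$ gives a bundle $E$ satisfying \eqref{uniform} with uniform constants.

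Choose $v$ in a strongly connected component which no edge leaves. There are two loops at $v$ beginning with different edges. Their backward holonomy maps are injective and have disjoint images. So the $2^j$ words of length $j$ in these loops give distinct points $z^*$. These points lie on closed orbits of period $O(j)$, and each such orbit meets the chart $O(j)$ times. Hence there are at least $2^j/(Cj)$ such orbits.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{symplectic}
Suppose that the flow preserves a 2-form $\omega$ with kernel $\R X$. Then $\omega$ is non-degenerate on each section and is preserved by holonomy. We first show that every closed orbit obtained from a loop in \S\ref{loops} is hyperbolic.

Let $F$ be the forward holonomy around the loop, defined near $z^*$. The map $dF(z^*)$ expands $E$. By maximality of $k$, it has no other eigenvalue outside the unit circle. Since it is symplectic, it has exactly $k$ eigenvalues inside the unit circle, and its center space is symplectic of dimension $2l=d-2k$.

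Suppose that $l>0$, and let $W$ be a $C^1$ local center manifold of $F$. Its tangent space meets $E$ trivially, so
\begin{equation}\label{center}
|z-z^*|\le C|y-h^*(u)|\qquad\text{for }z=(u,y)\in W\text{ near }z^*.
\end{equation}
Given such a point $z$, let $g$ be the translate of $h^*$ by the constant $y-h^*(u)$. Its graph passes through $z$. Since $h^*$ is within $\alpha/2$ of $v$ and satisfies \eqref{margin}, we have $g\in\BB_v$. As long as the iterates $F^jz$ remain near $z^*$, they lie both in $W$ and on the graphs of $\TT^jg$. By \eqref{center},
\[
|F^jz-z^*|\le C\|\TT^jg-h^*\|_0\le C\min\{2L^{jn}|z-z^*|,\ e(jn)\}.
\]
By Lemma \ref{contract}, the right side is small for all $j$ when $z$ is close enough to $z^*$. So the iterates do remain near $z^*$, and a neighborhood of $z^*$ in $W$ shrinks uniformly to $z^*$. But $\omega^l$ restricts to an $F$-invariant volume form on $W$ near $z^*$. This is a contradiction. Thus $d=2k$, and the orbit is hyperbolic.

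The bundle $E$ is now Lagrangian, so $\omega$ identifies $\mathcal N/E$ with the dual of $E$. By \eqref{uniform}, the flow expands $E$ and contracts $\mathcal N/E$ at uniform rates along all of these orbits. The invariant complement of $E$ is then given by a uniformly convergent geometric series, and is uniformly contracted. So the closure of the union of these orbits is a hyperbolic set.

There are infinitely many of these orbits, and their local stable and unstable manifolds have uniform size and angle. Two distinct ones therefore pass close enough to have transverse heteroclinic intersections in both directions. The inclination lemma gives a transverse homoclinic orbit. \qed

\section{Density of hyperbolic closed geodesics}\label{density}

\subsection{Proof of Theorem \ref{B}}
Ruggiero \cite{Ru2} proved that an expansive geodesic flow on a closed manifold without conjugate points is topologically transitive and has local product structure. We use the latter in the following form. For every $\eps>0$ and any two sufficiently close points $p,q$, there is an orbit which, up to a small time shift, stays $\eps$-close to the orbit of $p$ in the past and to the orbit of $q$ in the future.

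It follows that $W^u(\gamma)$ is dense for every hyperbolic closed orbit $\gamma$. Indeed, any open set $U$ contains a point $x$ with dense backward orbit. Choose $q=f_{-t}x$ close to a point $p\in\gamma$. For small $\eps$, the orbit given by local product structure lies in $W^u(\gamma)$ and meets $U$.

In the directed graph of \S\ref{loops}, select one edge at each vertex. Following selected edges from any vertex leads to one of finitely many cycles. By \S\ref{symplectic}, these cycles give a finite set $\mathcal O$ of hyperbolic closed orbits, with strong unstable manifolds of dimension $k$.

Let $\gamma\in\mathcal O$, and let $U$ be open and non-empty. Choose a small $k$-disc in $U$ contained in a strong unstable manifold of $\gamma$. If it is small enough, it has pasts of every length. By Theorem \ref{expansion}, a piece of it is carried to a state, which lies in some $\BB_v$. Now follow the selected edges. Once a cycle is reached, the graphs obtained after each turn converge in $C^1$ to its fixed graph $h^*$.

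Pulling these graphs back gives nested compact subsets of the disc. Let $z$ be a point in their intersection. The maps $\psi$ for successive turns converge to the contraction fixing $u^*$. So the forward orbit of $z$ converges to the orbit $\gamma'\in\mathcal O$ of the cycle, and the tangent spaces of the graphs converge to its unstable space. Therefore $W^u(\gamma)$ meets $W^s(\gamma')$ transversally at $z\in U$.

The map $\gamma\mapsto\gamma'$ of the finite set $\mathcal O$ has a periodic point. This gives a cycle of transverse connections passing through $U$. Hence the homoclinic class of some element of $\mathcal O$ meets $U$. Since $U$ was arbitrary, these finitely many closed invariant sets cover $T^1M$. One of them contains a point with dense orbit, so it is all of $T^1M$. \qed

\subsection{What remains open}
Our argument chooses which part of a disc to follow, and it gives no control of the time needed to make a badly folded disc regular in terms of its complexity. For this reason, we do not prove that the measure of maximal entropy in Theorem \ref{B} is hyperbolic, or that our horseshoes approximate its entropy. We also use the absence of thin strips at every point. It would be interesting to replace this with a pressure gap for the non-expansive set, as in \cite{BCFT,CT}.

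\end{document}
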